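\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Universality classes for coupled Burgers equations]{Infinitely many universality classes for stationary coupled Burgers equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the KPZ exponent $z=3/2$ is not universal among coupled Burgers equations satisfying the trilinear condition. For a Galilean invariant system with one scalar and $n$ vector components, which preserves white noise, the lower and upper dynamical exponents of the scalar component lie between $\frac43+\frac cn$ and $\frac43+C\sqrt{\log n/n}$ when $n$ is large. Hence there are infinitely many universality classes. Over all non-degenerate trilinear systems, the supremum of the growth exponent of the interface is $3/8$, and it is never attained. All estimates also hold for the coupled Sasamoto-Spohn models at fixed asymmetry.

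The main step is the construction of a hidden, almost conserved quantity: a clock that reads the time along a Brownian curve in $\R^n$ from its shape alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, model and results}

This article answers two questions on the long-time behaviour of coupled Burgers equations that preserve white noise. The first is whether, in the absence of a free component, they always have the exponents of the KPZ equation. We prove that they do not. The second is how much faster than $t^{1/3}$ their interfaces can roughen. We prove that the threshold is $t^{3/8}$: it can be approached as closely as one likes, but every system stays below it by a power.

Section \ref{sec:background} recalls the equations and the predicted exponents. The results are stated in Section \ref{sec:results}.

\subsection{Coupled Burgers equations}\label{sec:background}

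Let $u=(u_0,\dots,u_{K-1})$ solve
\begin{equation}\label{eq:CB}
\partial_tu_a=\tfrac12\partial_x^2u_a+\sum_{b,b'}\Gamma^a_{bb'}\,\partial_x(u_bu_{b'})+\partial_x\xi_a,
\end{equation}
where the $\xi_a$ are independent space-time white noises. We always assume the trilinear condition: $\Gamma$ is symmetric in its three indices. White noise is then invariant \cite{FH}, and stationary energy solutions on a torus exist and are unique \cite{GP}. They are the weakly asymmetric limits of multi-species zero-range processes \cite{BFS} and of the coupled Sasamoto-Spohn models of Butelmann and Moreno Flores \cite{BM}.

For $K=1$, the height fluctuations and the diffusivity both grow like $t^{1/3}$ \cite{BQS}, which corresponds to the dynamical exponent $z=3/2$. The classical explanation is that the Brownian invariant measure gives the roughness exponent $1/2$, while Galilean invariance, or simply the scaling of the non-linearity, forces this exponent and $z$ to add up to $2$. This reasoning does not involve $K$. Roy, Dhar, Khanin, Kulkarni and Spohn \cite{R1} conjecture $z=3/2$ for all two-component trilinear systems without a free component, and support it numerically. The argument is discussed further in \cite{R2}, where the lack of Galilean invariance is pointed out as a possible weakness. The value $3/2$ is also found in simulations with more components \cite{SKP} and in the large-$K$ limit of \cite{DMKB}. For modes with distinct velocities, other exponents are predicted \cite{Sp,PSSS}, all in $[3/2,2]$.

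We know of no rigorous determination of these exponents for a genuinely coupled system \eqref{eq:CB}. The general tool is the resolvent method of Landim, Quastel, Salmhofer and Yau \cite{LQSY}. In dimension one it places the diffusivity between $t^{1/4}$ and $t^{1/2}$, in the sense of Laplace transforms. See \cite{BG} for a model with two conservation laws.

Our counterexample is the trilinear case of the equations of Erta\c{s} and Kardar \cite{EK1,EK2} for a line drifting through a random medium. It has a scalar component $u_0$ and a vector component $v=(u_1,\dots,u_n)$:
\begin{equation}\label{eq:On}
\begin{aligned}
\partial_tu_0&=\tfrac12\partial_x^2u_0+\partial_x\big(\alpha u_0^2+\gamma|v|^2\big)+\partial_x\xi_0,\\
\partial_tv&=\tfrac12\partial_x^2v+2\gamma\,\partial_x(u_0v)+\partial_x(\xi_1,\dots,\xi_n).
\end{aligned}
\end{equation}
When $\alpha=\gamma$ it has the exact Galilean symmetry $(u_0,v)(x,t)\mapsto(m+u_0,v)(x+2\gamma mt,t)$.

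\subsection{The discrete model and the main results}\label{sec:results}

Let $N$ and $1/\delta$ be positive integers. On the lattice $\delta\Z/N\Z$, write $\int_\delta$ for $\delta\sum_x$, $\nabla f(x)=\delta^{-1}(f(x+\delta)-f(x))$ and $\nabla^-f(x)=\nabla f(x-\delta)$. The coupled Sasamoto-Spohn model with mesh $\delta$ is
\begin{equation}\label{eq:SS}
du_a=\nabla^-\Big[\big(\tfrac12\nabla u_a+J_a\big)dt+\delta^{-1/2}d\beta_a\Big],\qquad J_a=\sum_{b,b'}\Gamma^a_{bb'}P^a_{bb'},
\end{equation}
where the $\beta_a(x)$ are independent Brownian motions and, with $u^+(x)=u(x+\delta)$,
\[
P^a_{bb'}=\begin{cases}
\frac16(2u_bu_{b'}+u_bu_{b'}^++u_b^+u_{b'}+2u_b^+u_{b'}^+)&\text{if $a,b,b'$ are all equal or all distinct},\\
u_bu_b^+&\text{if }b=b'\ne a,\\
\frac12(u_bu_{b'}+u_b^+u_{b'}^+)&\text{otherwise.}
\end{cases}
\]
This is the model of \cite{BM} with asymmetry $\delta^{1/2}$, after diffusive rescaling. The case $\delta=1$ is that of fixed asymmetry. Let $\mu$ be the law under which the $u_a(x)$ are independent centered Gaussians of variance $1/\delta$. It is proved in \cite{BM} that $\mu$ is invariant and that, as $\delta\to0$, the stationary process converges in law in $C([0,T],(\mathcal S')^K)$ to the energy solution of \eqref{eq:CB} on $\R/N\Z$. (The statement there is for $N=1$; other lengths follow by scaling.) We refer to this limit as the case $\delta=0$. All processes below are stationary.

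For $k\in\frac{2\pi}N\Z\cap(-\frac\pi\delta,\frac\pi\delta]$, let $\hat u_a(k,t)=N^{-1/2}\int_\delta u_a(x,t)e^{-ikx}dx$, so that $\E|\hat u_a|^2=1$. We study the \emph{relaxation time}, the \emph{width} and the \emph{diffusivity}:
\begin{align*}
\tau_a(k)&=\inf\Big\{t>0:\ \E\Big|\frac1t\int_0^t\hat u_a(k,s)\,ds\Big|^2\le\frac14\Big\},\\
\mathcal W_a(t)^2&=\frac1N\sum_{k\neq0}\frac{\E|\hat u_a(k,t)-\hat u_a(k,0)|^2}{k^2},\qquad
\mathcal D_a(k,t)=\frac{\E|\hat u_a(k,t)-\hat u_a(k,0)|^2}{k^2t}.
\end{align*}
If $u_a=\partial_xh_a$, then $\mathcal W_a(t)^2$ is the mean square deviation of $h_a(\cdot,t)-h_a(\cdot,0)$ from its spatial average. KPZ scaling would mean $\tau\approx|k|^{-3/2}$, $\mathcal W\approx t^{1/3}$ and, for small $k$, $\mathcal D\approx t^{1/3}$.

\begin{theorem}\label{thm:lower}
There are absolute constants $n_0,C_0$ with the following property. Let $n\ge n_0$, $\eps_n=C_0\sqrt{\log n/n}$, $\alpha\in\R$ and $\gamma\ne0$, and let $\Gamma$ be the tensor of \eqref{eq:On}. There is $C=C(\Gamma)$ such that, for all $N$ and all $\delta\in\{0,1,\frac12,\frac13,\dots\}$,
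\begin{align}
\tau_0(k)&\le C|k|^{-4/3-\eps_n}&&\text{for }0<|k|\le1/C,\label{eq:T1}\\
\mathcal W_0(t)&\ge C^{-1}t^{3/8-\eps_n}&&\text{for }C\le t\le N,\label{eq:T2}\\
\mathcal D_0(k,t)&\ge C^{-1}t^{1/2-\eps_n}&&\text{for }k\ne0,\ C\le t\le1/|k|.\label{eq:T3}
\end{align}
Moreover, for $0<|k|\le\frac12$ and $1\le t\le k^{-2}$,
\begin{equation}\label{eq:T4}
\E\Big|\frac1t\int_0^t\hat u_0(k,s)\,ds\Big|^2\le C|k|^{-1}t^{-3/4+\eps_n}.
\end{equation}
\end{theorem}

In particular, the system has no continuous limit under the $1:2:3$ scaling. Indeed, the process $s\mapsto\hat u_0(k,s|k|^{-3/2})$ has standard Gaussian marginals, while by \eqref{eq:T4} its average over every interval tends to zero as $k\to0$, once $\eps_n<1/12$.

The second theorem applies to general tensors. Let $|\Gamma|$ be the Euclidean norm of $\Gamma$, and let $s(\Gamma)=\min_{|e|=1}|\sum_ae_a\Gamma^a|$. We call $\Gamma$ \emph{non-degenerate} if $s(\Gamma)>0$. This only excludes that some linear combination of the components of \eqref{eq:CB} solves the linear equation.

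\begin{theorem}\label{thm:upper}
There is an absolute constant $c_0>0$ with the following property. Let $\Gamma$ be trilinear and non-degenerate, and let $\eta=c_0s(\Gamma)^2/|\Gamma|^2$. There is $C=C(\Gamma)$ such that, for all $N$, $\delta$, $a$, $k\neq0$ and $1\le t\le N^{3/2}$,
\[
\mathcal D_a(k,t)\le Ct^{1/2-\eta},\qquad\mathcal W_a(t)\le Ct^{3/8-\eta},
\]
and $\tau_a(k)\ge C^{-1}|k|^{-4/3-\eta}$ if $|k|\le1/C$.
\end{theorem}

For \eqref{eq:On} with $\alpha=\gamma=1$ we have $|\Gamma|^2=3n+1$ and $s(\Gamma)^2=2$. This gives the following.

\begin{corollary}
For the Galilean invariant system \eqref{eq:On} with $\alpha=\gamma=1$, let $z_n^-$ and $z_n^+$ be the lower and upper limits of $\log\tau_0(2\pi/N)/\log N$ as $N\to\infty$. For $n\ge n_0$,
\[
\frac43+\frac{c_0}{2n}\le z_n^-\le z_n^+\le\frac43+C_0\sqrt{\frac{\log n}n}.
\]
Hence infinitely many of the intervals $[z_n^-,z_n^+]$ are pairwise disjoint and lie below $3/2$.
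\end{corollary}

The mechanism is geometric. Let $H$ be the curve in $\R^n$ with $\partial_xH=v$. The non-linearity acts on it by $\partial_tH=2\gamma u_0\partial_xH$, so it only reparametrizes the curve. Suppose that we can measure the duration of a piece of the curve from its shape at resolution $\sqrt\ell$. This clock is a mass transported by $u_0$, with variance $\ell$ per unit length. Together with $u_0$ it forms a sound wave of speed $\ell^{-1/2}$. If the noise needs the full diffusive time $\ell^2$ to destroy the clock, then balancing $\ell^2$ with the period $\ell^{1/2}/k$ gives $\tau\approx k^{-4/3}$.

The difficulty is that natural functionals of the shape, such as maxima, depend on a few points of the curve and are destroyed much faster. We average soft maxima of a random potential whose gradient changes direction at every scale. In high dimension, two independent potentials select almost independent points, and this spreads the dependence evenly along the curve.

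\begin{remark}
Bounding transport from below by almost conserved quantities goes back to Mazur \cite{Ma}; see \cite{Do} for superdiffusion. Our variational framework is that of \cite{LQSY}, and Theorem \ref{thm:upper} uses the hole-filling trick of Widman \cite{Wi}. Heuristically, a change of behaviour can be seen in the one-loop renormalization group of \cite{EK1,EK2}: for $n>4$, the ratio of the effective viscosities of $u_0$ and $v$ flows to infinity. We believe that this observation goes back to those papers, and we do not claim it. In critical dynamics such a situation is known as weak dynamic scaling \cite{DP}.
\end{remark}

\begin{remark}
The value of $n_0$ given by the proof is very large, and the conjecture of \cite{R1} for two components remains open. We do not prove that $z_n^-=z_n^+$.
\end{remark}

\subsection{Structure of the article}

Section \ref{sec:gen} collects facts on the generator. The clock is built in Section \ref{sec:clock}, and its continuity equation is derived in Section \ref{sec:dyn}. Theorem \ref{thm:upper} is proved in Section \ref{sec:upper}, independently of the clock, and Theorem \ref{thm:lower} in Section \ref{sec:lower}. The appendix contains the Brownian estimate on which the clock rests.

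\subsection{General notations}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. The space $\mathscr C$ consists of the smooth functions whose derivatives of all orders have polynomial growth. Constants $c,C>0$ depend only on $\Gamma$, unless they are called absolute. In Sections \ref{sec:clock} and \ref{sec:dyn} and in the appendix, $\eps$ stands for an absolute multiple of $\sqrt{\log n/n}$, which may increase from line to line. We take $n_0$ so large that $\eps<1/20$ throughout.

We work with $\delta>0$. The Fourier modes have Gaussian marginals, so second moments of their increments and time averages converge as $\delta\to0$. All our statements are deduced from bounds on such moments which are uniform in $\delta$. They therefore hold for $\delta=0$ as well.

\section{The generator and its resolvent}\label{sec:gen}

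\subsection{The generator}

Let $D^a_x=\delta^{-1}\partial/\partial u_a(x)$, so that $\E[u_a(x)\Psi]=\E[D^a_x\Psi]$. The generator of \eqref{eq:SS} is $L=S+A$, where $S$ is symmetric and
\[
\cE(\Psi):=\langle\Psi,-S\Psi\rangle=\frac12\sum_a\E\int_\delta|\nabla D^a_x\Psi|^2dx,\qquad A=-\sum_a\int_\delta J_a(x)\nabla D^a_x\,dx.
\]
By \cite[Section 3.1 and Appendix B]{BM}, $A$ is antisymmetric and annihilates $\int_\delta|u|^2$. The symbol of $\nabla$ is $d(q)=(e^{i\delta q}-1)/\delta$, and $\frac2\pi|q|\le|d(q)|\le|q|$ for $|q|\le\pi/\delta$. For $\lambda>0$, put $\|\Psi\|_{1,\lambda}^2=\lambda\|\Psi\|^2+\cE(\Psi)$ and let $\|\cdot\|_{-1,\lambda}$ be the dual norm.

\begin{lemma}\label{lem:res}
Let $Y\in L^2(\mu)$ be real, $g=(\lambda-L)^{-1}Y$ and $g^*=(\lambda-L^*)^{-1}Y$. For $\Psi\in\mathscr C$,
\[
\langle g,(\lambda-S+A)\Psi\rangle=\langle Y,\Psi\rangle=\langle g^*,(\lambda-S-A)\Psi\rangle,
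\]
and $\|g\|_{1,\lambda}^2=\|g^*\|_{1,\lambda}^2=\langle Y,g^*\rangle=\langle Y,g\rangle=:Q_\lambda(Y)$. In particular $Q_\lambda(Y)\le\|Y\|_{-1,\lambda}^2$.
\end{lemma}

\begin{proof}
It is enough that $\mathscr C$ be a core for $L$ and $L^*$, that is, that $(\lambda-S\mp A)\mathscr C$ be dense. A function $f$ orthogonal to this space solves an elliptic equation on almost every affine subspace where the masses $\int_\delta u_a$ are fixed, so it is smooth there. Test the equation against $\zeta^2f$, where $\zeta$ is a radial cutoff. As $A\zeta=0$, we get $\lambda\|\zeta f\|^2\le C_\delta\operatorname{Lip}(\zeta)^2\|f\|^2$. Letting $\zeta\to1$ gives $f=0$.
\end{proof}

\subsection{Spectral measures and the martingale decomposition}

Let $\nu_Y$ be the spectral measure of the stationary process $Y_t=Y(u(t))$. Then
\begin{equation}\label{eq:spec}
Q_\lambda(Y)=\int\frac{\lambda\,\nu_Y(d\omega)}{\lambda^2+\omega^2},\qquad
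\E\Big(\int_0^sY_r\,dr\Big)^2=\int\frac{4\sin^2(\omega s/2)}{\omega^2}\nu_Y(d\omega)\le8t\,Q_{1/t}(Y)
\end{equation}
for $s\le t$. Let $X$ be a real linear combination of $\hat u_a(k)$ and $\hat u_a(-k)$ with $\|X\|\le1$. Its martingale part has variance $2t\cE(X)\le k^2t$, and $Q_\lambda(SX)\le\cE(X)\le k^2$. Hence
\begin{equation}\label{eq:mart}
\E\Big(X_t-X_0-\int_0^t(AX)_s\,ds\Big)^2\le Ck^2t.
\end{equation}

\section{An intrinsic clock}\label{sec:clock}

In this section and the next, $\Gamma$ is the tensor of \eqref{eq:On}. Set
\[
M=e^{\sqrt{n\log n}},\qquad R=M^{j_*},\qquad\ell=R^2,\qquad\Lambda=2n^{j_*},
\]
where $j_*$ is an integer, large in terms of $n$. Assume $N\ge8\ell$. Since $n^{j_*}=R^{\sqrt{\log n/n}}$, every fixed power of $\Lambda$ or of $\log R$ is at most $CR^\eps$.

\subsection{Smoothed fields}

Fix a smooth even function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\varphi$ be the Schwartz function with Fourier transform $\chi$. We extend the fields periodically to $\delta\Z$, and lattice convolutions run over $\delta\Z$. For $x\in\R$, define
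\[
U(x)=\int_\delta\varphi(x-y)u_0(y)\,dy,\qquad V(x)=\int_\delta\varphi(x-y)v(y)\,dy,\qquad H(x)=\int_0^xV(y)\,dy.
\]
Comparing Fourier coefficients, we see that $V$ has the law of $\varphi*dB$, where $B$ is a standard Brownian motion in $\R^n$ with $N$-periodic increments and $B(0)=0$. In particular $V$ is stationary under real translations, and its law does not depend on $\delta$. By Parseval's identity, in this realization,
\begin{equation}\label{eq:HB}
\E|H(x)-B(x)|^2\le C,\qquad|x|-C\le\Var H_i(x)\le|x|\quad\text{for }|x|\le N.
\end{equation}
If a functional $F$ of $V$ has the derivative $F'(x)=\delta F/\delta V(x)$, then $D_yF=(\varphi*F')(y)$. The Gaussian Poincar\'e inequality and Parseval's identity give
\begin{equation}\label{eq:poinc}
\Var F\le\E\int_0^N|F'(x)|^2dx,\qquad\cE(F)\le\E\int_0^N|\partial_xF'(x)|^2dx.
\end{equation}

\subsection{Definition of the clock}

Let $\theta=(\theta_{j,i})$ be independent uniform angles, and define
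\begin{equation}\label{eq:W}
W(y)=\sum_{j=1}^{j_*}n^{j_*-j}M^j\sum_{i=1}^n\cos\big(M^{-j}y_i+\theta_{j,i}\big),\qquad y\in\R^n.
\end{equation}
Then $|W|\le2nR$ and $1+|\nabla W|\le\Lambda$. (On functions of $y\in\R^n$, $\nabla$ is the usual gradient.) Given a center $o\in\R^n$, put
\[
f(y)=\exp\Big(\frac{W(y)-\langle y-o\rangle}R\Big).
\]
Let $\varpi$ be the product of the measure $R^{-n}do$ and the law of $\theta$. Then $|\nabla\log f|\le\Lambda/R$, and
\begin{equation}\label{eq:fint}
c\le R^{-n}\int f(y)\,do\le C\qquad\text{for all }y,\theta.
\end{equation}
For an interval $I=[x_-,x_+]$ with $|I|\le N/2$, and for $x\in I$, define
\[
Z_I=\Big(\int_If(H(x))^Rdx\Big)^{1/R},\qquad F_I=\int Z_I\,d\varpi,\qquad\rho_I(x)=\int f(H(x))^RZ_I^{1-R}\,d\varpi.
\]
The quantity $Z_I$ is a soft maximum of $f$ along the curve, and $F_I$ is our clock. It belongs to $\mathscr C$, because the derivatives of $\log f$ are bounded. A translation of $\R^n$ is absorbed by a shift of $(o,\theta)$, which preserves $\varpi$. Hence $F_I$, $\rho_I$ and the derivatives of $F_I$ do not change when a constant is added to $H$.

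The derivative of $F_I$ with respect to $H(x)$, $x\in I$, is
\[
G_I(x)=\int f(H(x))^RZ_I^{1-R}\,\nabla\log f(H(x))\,d\varpi.
\]
We have $\int_IG_I=0$, and
\begin{equation}\label{eq:ident}
|G_I|\le\frac\Lambda R\rho_I,\qquad V\cdot G_I=\frac1R\partial_x\rho_I,\qquad\pm\partial_{x_\pm}F_I=\frac1R\rho_I(x_\pm).
\end{equation}
The middle identity expresses that $F_I$ is almost invariant under reparametrization. The second derivative of $F_I$ in $H$ is the sum of a term carried by the diagonal and of a kernel whose trace is
\[
\kappa_I(x,x')=(1-R)\int f(H(x))^Rf(H(x'))^RZ_I^{1-2R}\,\nabla\log f(H(x))\cdot\nabla\log f(H(x'))\,d\varpi.
\]
This kernel is symmetric, and
\begin{equation}\label{eq:kappa}
\int_I|\kappa_I(x,x')|\,dx'\le\Lambda^2R^{-1}\rho_I(x).
\end{equation}

\subsection{Static estimates}

We will see that $F_I=\int_I\rho_I$ is of order $|I|/\ell$. The next lemma is our key estimate. It says that this mass is spread almost evenly.

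\begin{lemma}\label{lem:rho}
Let $2\ell\le|I|\le N/2$ and $w_I(x)=(1+(x-x_-)\wedge\ell)^{-1/2}(1+(x_+-x)\wedge\ell)^{-1/2}$. For $x\in I$ and every linear function $\zeta$ of $u$,
\[
\|\rho_I(x)\|\le CR^\eps w_I(x),\qquad\|\zeta\rho_I(x)\|\le CR^\eps w_I(x)\|\zeta\|.
\]
\end{lemma}

We prove it in Appendix \ref{app}. Note that
\begin{equation}\label{eq:wint}
\int_Iw_I\le C|I|/\ell.
\end{equation}

The clock is also almost additive. For intervals with disjoint interiors, let $\Omega(I,I')=\int Z_I\wedge Z_{I'}\,d\varpi$. If they are adjacent, then $Z_I\vee Z_{I'}\le Z_{I\cup I'}\le Z_I+Z_{I'}$, so that
\begin{equation}\label{eq:add}
0\le F_I+F_{I'}-F_{I\cup I'}\le\Omega(I,I').
\end{equation}

\begin{lemma}\label{lem:add}
\begin{enumerate}
\item[(i)] If $I,I'$ are adjacent and $|I\cup I'|\le N/2$, then $\|\Omega(I,I')\|\le C$.
\item[(ii)] $F_I'$ vanishes outside $I$, and $\|F_I'(x)\|\le C\Lambda/R$. Hence $\Var F_I\le CR^\eps|I|/\ell$.
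\item[(iii)] The function $e(l)=\E F_{[0,l]}$ satisfies $e'(l)\ge c/\ell$ for $C\ell\le l\le N/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $I_i=[i\ell,(i+1)\ell]$ and $\Xi_i=R^{-1}\sup_{I_i}|H-H(i\ell)|$. By \eqref{eq:HB}, the $\Xi_i$ have uniformly Gaussian tails. We have $Z_{I_i}\le C\exp(\Xi_i-|H(i\ell)-o|/R)$. Using $|y-o|\vee|y'-o|\ge\frac14|y-y'|+\frac12|y-o|$, we obtain
\[
\Omega(I_i,I_j)\le Ce^{\Xi_i+\Xi_j}\exp\big(-|H(i\ell)-H(j\ell)|/4R\big).
\]
If $0<|i-j|\ell\le N$, the density of $(H(i\ell)-H(j\ell))/R$ is at most $C|i-j|^{-n/2}$. H\"older's inequality gives
\begin{equation}\label{eq:cells}
\|\Omega(I_i,I_j)\|\le C|i-j|^{-n/8}.
\end{equation}
Place the common endpoint of $I$ and $I'$ at the origin and cover both intervals by cells. Then $\Omega(I,I')$ is at most a sum of $\Omega(I_i,I_j)$ over $i<0\le j$, and the bounds \eqref{eq:cells} are summable for $n>16$.

(ii) We have $F_I'(x)=\mathbf 1_I(x)\int_x^{x_+}G_I$. Write $Z=Z_I$, $Z_1=Z_{[x_-,x]}$ and $Z_2=Z_{[x,x_+]}$. Let $\dot Z_2$ be the gradient of $Z_2$ under translations of $H$. Then $|\dot Z_2|\le\Lambda Z_2/R$ and $\int\dot Z_2\,d\varpi=0$, so
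\[
F_I'(x)=\int(Z_2/Z)^{R-1}\dot Z_2\,d\varpi=\int\big((Z_2/Z)^{R-1}-1\big)\dot Z_2\,d\varpi.
\]
Since $Z_2^RZ^{1-R}=Z-Z_1^RZ^{1-R}\ge Z_2-Z_1$, we have $Z_2(1-(Z_2/Z)^{R-1})\le Z_1\wedge Z_2$. Thus $|F_I'(x)|\le\frac\Lambda R\Omega([x_-,x],[x,x_+])$. Now apply (i) and \eqref{eq:poinc}.

(iii) Jensen's inequality and \eqref{eq:fint} give $F_{I_i}\ge c$. For non-negative numbers, $\max_i z_i\ge\sum_iz_i-\sum_{i<j}z_i\wedge z_j$. Apply this to the $Z_{I_i}$ with $I_i\subset[0,l]$ and $i$ a multiple of a large constant. By \eqref{eq:cells}, we get $e(l)\ge cl/\ell$ for $l\ge\ell$. By \eqref{eq:ident} and stationarity, $e'(l)=R^{-1}\E\rho_{[-l,0]}(0)$. This decreases with $l$, because $\rho_I(x)$ decreases when $I$ grows. So $e$ is concave, and by \eqref{eq:add} and (i),
\[
e'(l)\ge\frac{e(2l)-e(l)}l\ge\frac{e(l)-C}l\ge\frac c\ell.\qedhere
\]
\end{proof}

\section{Dynamical estimates}\label{sec:dyn}

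\subsection{The continuity equation}

Given a random field $\sigma=(\sigma_0,\dots,\sigma_n)$ on $\delta\Z$ or on $\delta\Z/N\Z$, we write $Y=\Div\sigma$ if
\[
\langle\Psi,Y\rangle=\sum_a\E\int_\delta\sigma_a(z)\nabla D^a_z\Psi\,dz\qquad\text{for all }\Psi\in\mathscr C.
\]
By Gaussian integration by parts,
\begin{equation}\label{eq:ibp}
\int_\delta\sigma_0(z)\nabla u_0(z)\,dz=\Div(\sigma_0,0,\dots,0)\qquad\text{if $\sigma_0$ depends only on $v$.}
\end{equation}

\begin{lemma}\label{lem:cont}
For $2\ell\le|I|\le N/2$,
\[
AF_I=\frac{2\gamma}R\big(U(x_+)\rho_I(x_+)-U(x_-)\rho_I(x_-)\big)+\Div\sigma_I,
\]
where $\|\sigma_I(z)\|\le CR^{\eps-1}\int_I\langle x-z\rangle^{-2}w_I(x)\,dx$ for $z\in\delta\Z$.
\end{lemma}

\begin{proof}
Let $\psi,\varphi_1,\varphi_2$ have the Fourier transforms
\[
\hat\psi(q)=\chi(q)\frac{\sin\delta q}{\delta q},\qquad\frac{iq\chi(q)}{d(q)},\qquad\frac{\hat\psi(q)-\chi(q)}{d(q)}.
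\]
They are Schwartz functions, uniformly in $\delta\le1$. We have $Av(y)=\gamma\delta^{-1}((u_0v)(y+\delta)-(u_0v)(y-\delta))$. Hence $AV=2\gamma\partial_x\Theta$ with $\Theta(x)=\int_\delta\psi(x-y)u_0(y)v(y)dy$, and $AF_I=2\gamma\int_IG_I\cdot\Theta$. Decompose
\[
\Theta=UV+\Theta_1+U\zeta,
\]
where
\[
\Theta_1(x)=\int_\delta\psi(x-y)(u_0(y)-U(x))v(y)\,dy,\qquad\zeta(x)=\int_\delta(\psi-\varphi)(x-y)v(y)\,dy.
\]

\emph{The term $UV$.} By \eqref{eq:ident}, $\int_IUV\cdot G_I=R^{-1}[U\rho_I]_{x_-}^{x_+}-R^{-1}\int_I\rho_I\,\partial_xU$. Since $\partial_xU(x)=\int_\delta\varphi_1(x-z)\nabla u_0(z)dz$, the last integral has the required form by \eqref{eq:ibp} and Lemma \ref{lem:rho}.

\emph{The term $\Theta_1$.} Poisson summation gives $\int_\delta\varphi(x-y')dy'=1$. Therefore $u_0(y)-U(x)=\int_\delta T(x,y,z)\nabla u_0(z)dz$, with
\[
T(x,y,z)=\int_\delta\varphi(x-y')\big(\mathbf 1_{y'\le z<y}-\mathbf 1_{y\le z<y'}\big)dy'.
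\]
If $z$ lies between $y$ and $y'$, then $\langle x-z\rangle\le\langle x-y\rangle\langle x-y'\rangle$. So $|T|\le C\langle x-y\rangle^2\langle x-z\rangle^{-2}$. We apply \eqref{eq:ibp} with
\[
\sigma_0(z)=\int_IG_I(x)\cdot\Big(\int_\delta\psi(x-y)T(x,y,z)v(y)\,dy\Big)dx.
\]
The inner integral is linear in $v$, with norm at most $C\langle x-z\rangle^{-2}$. We conclude by \eqref{eq:ident} and Lemma \ref{lem:rho}.

\emph{The term $U\zeta$.} Let $\mathcal T_x^i=\int_\delta(\psi-\varphi)(x-y)D_y^i\,dy=\int_\delta\varphi_2(x-z)\nabla D_z^i\,dz$. Integrating by parts in $v$,
\[
\E\Big[\Psi\int_IU\zeta\cdot G_I\Big]=\sum_{i=1}^n\E\int_IU(x)G_{I,i}(x)\mathcal T^i_x\Psi\,dx+\E\Big[\Psi\int_IU(x)\sum_{i=1}^n\mathcal T_x^iG_{I,i}(x)\,dx\Big].
\]
The first term corresponds to $\sigma_i(z)=\int_I\varphi_2(x-z)U(x)G_{I,i}(x)dx$, which is bounded as before.

For the second term, note that $(\psi-\varphi)*\varphi$ is even and has integral zero. It has an odd Schwartz primitive, whose $N$-periodization we call $\phi$. By Poisson summation, $\mathcal T_x^iH_i(x')=\phi(x'-x)$ up to a constant in $x'$, and this constant has no effect on $G_I$. As $\phi(0)=0$, the diagonal part of the second derivative of $F_I$ does not contribute. Since $\kappa_I$ is symmetric and $\phi$ is odd, the factor multiplying $\Psi$ is
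\[
\iint_{I^2}U(x)\phi(x'-x)\kappa_I(x,x')\,dx\,dx'=\frac12\iint_{I^2}\big(U(x)-U(x')\big)\phi(x'-x)\kappa_I(x,x')\,dx\,dx'.
\]
Here $U(x)-U(x')=\int_\delta\big(\int_{x'}^x\varphi_1(s-z)ds\big)\nabla u_0(z)dz$, with a kernel bounded by $C\langle x-x'\rangle^3\langle x-z\rangle^{-2}$. Also $|\phi(s)|\le C\langle s\rangle^{-3}$ for $|s|\le N/2$. We conclude by \eqref{eq:ibp}, \eqref{eq:kappa} and Lemma \ref{lem:rho}.
\end{proof}

\subsection{An almost conserved Fourier mode}

For $0<k\le\frac12$ in $\frac{2\pi}N\Z$, let
\begin{equation}\label{eq:X}
X=\sqrt{2/N}\int_\delta u_0(x)\sin(kx)\,dx=\sqrt{2/N}\int_0^NU(x)\sin(kx)\,dx.
\end{equation}

\begin{proposition}\label{prop:test}
There is $C_1=C_1(\Gamma)$ such that, if $\ell\ge C_1$ and $C_1\ell\le\lambda^{-1/2}\le1/k$, there is $F\in\mathscr C$ depending only on $v$ with
\[
\langle X,AF\rangle=k,\qquad\|F\|_{1,\lambda}^2\le C\ell^{\eps-1},\qquad\|AF-kX\|_{-1,\lambda}^2\le C\ell^\eps\big(\ell^{-1}+k^2\ell\lambda^{-1/2}\big).
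\]
\end{proposition}

\begin{proof}
Let $l=\pi/(2k)$, so that $C_1\ell\le l\le N/4$. Put $I(y)=[y-\frac l2,y+\frac l2]$ and
\[
F=\ell kN^{-1/2}\int_0^N\cos(ky)\,F_{I(y)}\,dy.
\]
We normalize $F$ at the end.

\emph{Step 1: the norm of $F$.} By stationarity, $\E F=0$. Lemma \ref{lem:add}(ii) gives $\|F'(x)\|\le C\Lambda RN^{-1/2}$. Since $\partial_xF_I'=-G_I$ on $I$, Lemma \ref{lem:rho}, \eqref{eq:ident} and \eqref{eq:wint} give $\|\partial_xF'(x)\|\le CR^{\eps-1}N^{-1/2}$. By \eqref{eq:poinc} and $\lambda\le\ell^{-2}$, we get $\|F\|^2_{1,\lambda}\le C\ell^{\eps-1}$.

\emph{Step 2: decomposition of $AF$.} The fields
\[
m^+(x)=R^{-1}\rho_{[x-l,x]}(x),\qquad m^-(x)=R^{-1}\rho_{[x,x+l]}(x)
\]
are stationary, depend only on $v$, and have mean $e'(l)$. By Lemma \ref{lem:cont} and $kl/2=\pi/4$,
\[
AF=2\gamma\ell kN^{-1/2}\int_0^NU(x)\Big(\cos(kx-\tfrac\pi4)m^+(x)-\cos(kx+\tfrac\pi4)m^-(x)\Big)dx+\Div\sigma.
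\]
Here $\sigma$ is the periodization of the superposition of the $\sigma_{I(y)}$. By \eqref{eq:wint}, $\|\sigma(z)\|\le CR^{\eps-1}N^{-1/2}$, so that
\begin{equation}\label{eq:div}
|\langle\Psi,\Div\sigma\rangle|\le CR^{\eps-1}\cE(\Psi)^{1/2}.
\end{equation}
Separating the means of $m^\pm$, we find
\begin{equation}\label{eq:AF}
AF=2\gamma\ell e'(l)\,kX+2\gamma k(Y^+-Y^-)+\Div\sigma,
\end{equation}
where $Y^\pm=N^{-1/2}\int_0^NU(x)\cos(kx\mp\frac\pi4)\,r^\pm(x)\,dx$ and $r^\pm=\ell(m^\pm-e'(l))$.

\emph{Step 3: fluctuations of the clock.} We treat $Y^+$; the other term is symmetric. Let $0\le x\le s\le\lambda^{-1/2}$. Then $[0,x]\subset[x-l,x]\subset[-l,x]$. Monotonicity of $\rho_I$ in $I$ and \eqref{eq:ident} give
\[
F_{[-l,s]}-F_{[-l,0]}\le\int_0^sm^+(x)\,dx\le F_{[0,s]}.
\]
By \eqref{eq:add} and Lemma \ref{lem:add}, $\E(\int_0^sr^+)^2\le C\ell^2+CR^\eps\ell s\le C\ell^{1+\eps}\lambda^{-1/2}$. By stationarity and the triangle inequality, the last bound holds for all $s>0$ with an extra factor $(1+s\sqrt\lambda)^2$. Let $\hat r(q)=N^{-1/2}\int_0^Nr^+e^{-iqx}dx$. By stationarity again,
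\[
\frac1N\sum_{q\in\frac{2\pi}N\Z}\frac{\E|\hat r(q)|^2}{\lambda+q^2}=\frac12\int_0^\infty\sqrt\lambda\,e^{-s\sqrt\lambda}\,\E\Big(\int_0^sr^+\Big)^2ds\le C\ell^{1+\eps}\lambda^{-1/2}.
\]
To bound $\|Y^+\|_{-1,\lambda}$, keep only the part of $S$ acting on $u_0$. Given $v$, $Y^+$ is a combination of its eigenfunctions $\hat u_0(q)$, $|q|\le1$, whose eigenvalues are $-|d(q)|^2/2$. The cosine shifts $q$ by $\pm k$, and $k^2\le\lambda$. Hence $\|Y^+\|_{-1,\lambda}^2$ is at most a constant times the sum just estimated.

\emph{Step 4: normalization.} As $r^\pm$ is centered and independent of $u_0$, we have $\langle X,Y^\pm\rangle=0$. By \eqref{eq:div}, \eqref{eq:AF} and Lemma \ref{lem:add}(iii), $|\langle X,AF\rangle|\ge k(c-CR^{\eps-1})\ge ck$. Multiply $F$ by the bounded constant which makes $\langle X,AF\rangle=k$. Then $AF-kX$ is this constant times the projection onto $X^\perp$ of the last two terms of \eqref{eq:AF}. Since $X$ is an eigenfunction of $S$, the projection does not increase $\|\cdot\|_{-1,\lambda}$.
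\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

In this section $\Gamma$ is any non-degenerate trilinear tensor, and $X$ is as in \eqref{eq:mart}. The theorem will follow from the next estimate.

\begin{proposition}\label{prop:upper}
If $c_0$ is small enough, then $Q_\lambda(AX)\le Ck^2\lambda^{-1/2+4\eta}$ for $N^{-3/2}\le\lambda\le1$.
\end{proposition}

\subsection{A bound which is uniform in the chaos degree}

Let $\fa_b(p)=N^{-1/2}\int_\delta e^{-ipx}D^b_x\,dx$. These are the annihilation operators of the complexified space $L^2(\mu)$. In the associated occupation basis, $-S$ multiplies a state with particles of momenta $p_1,p_2,\dots$ by $\frac12\sum|d(p_i)|^2$. Momenta are taken modulo $2\pi/\delta$, and $|p|$ is the distance to zero.

Insert $u=D+D^*$ in $A$ and put the result in normal order. The terms change the number of particles by $1$, $-1$ or $-3$. By antisymmetry, $A=A_+-A_+^*$, where
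\[
A_+=-N^{-1/2}\sum_{a,b,b'}\sum_{p,q}\Gamma^a_{bb'}(p,q)\,d(p+q)\,\fa_b^*(p)\fa_{b'}^*(q)\fa_a(p+q).
\]
The symbol $\Gamma^a_{bb'}(p,q)$ is symmetric under $(b,p)\leftrightarrow(b',q)$. It equals $\Gamma^a_{bb'}$ times a convex combination of $1$, $e^{-i\delta p}$, $e^{-i\delta q}$ and $e^{-i\delta(p+q)}$.

The usual bounds on $A_+$ deteriorate with the number of particles. We avoid this by measuring frequency with the operator
\[
\mathcal K=\sum_{b,p}\varsigma(p)\,\fa_b^*(p)\fa_b(p),\qquad\varsigma(p)=(|p|+N^{-1})^{1/4}.
\]
For $r\ge1/N$, let $\Pi_r$ be the projection on $\{\mathcal K\le r^{1/4}\}$. Its range consists of polynomials. On this range $-S\le r^2$, and all momenta have modulus at most $r$. Since $\varsigma$ is subadditive, the range is preserved by $A_+^*$.

\begin{lemma}\label{lem:Aplus}
If $\Pi_r\Phi=\Phi$ and $\Psi$ is a polynomial, then $|\langle\Phi,A_+\Psi\rangle|\le C|\Gamma|\,r^{1/2}\|\Phi\|\,\cE(\Psi)^{1/2}$, with $C$ absolute.
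\end{lemma}

\begin{proof}
Only $|p|,|q|\le r$ contribute. By the Cauchy--Schwarz inequality, $|\langle\Phi,A_+\Psi\rangle|^2$ is at most
\[
|\Gamma|^2\sum_{b,b',p,q}\varsigma(p)\varsigma(q)\|\fa_b(p)\fa_{b'}(q)\Phi\|^2\ \cdot\ \frac1N\sum_a\sum_{|p|,|q|\le r}\frac{|d(p+q)|^2\|\fa_a(p+q)\Psi\|^2}{\varsigma(p)\varsigma(q)}.
\]
The first sum is at most $\|\mathcal K\Phi\|^2\le r^{1/2}\|\Phi\|^2$. The second factor is at most $Cr^{1/2}\cE(\Psi)$, because $N^{-1}\sum_{|p|\le r}\varsigma(p)^{-2}\le Cr^{1/2}$.
\end{proof}

\subsection{Hole filling}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Apply Lemma \ref{lem:res} with $Y=AX=A_+X$. Put $Q=Q_\lambda(AX)$ and $F=g+g^*$. For every polynomial $Z$,
\begin{equation}\label{eq:F}
\langle A_+X,F\rangle=2Q,\qquad\|F\|_{1,\lambda}\le2\sqrt Q,\qquad|\langle AZ,F\rangle|\le2\sqrt Q\,\|Z\|_{1,\lambda}.
\end{equation}
The last bound holds because $\langle AZ,F\rangle=\langle(\lambda-S)Z,g^*-g\rangle$. Let $E(r)=\cE(\Pi_rF)$, a non-decreasing function bounded by $4Q$. We show that it decays like a power as $r$ decreases. In Steps 1 and 2, constants are absolute.

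\emph{Step 1: a test function.} Let $64/N\le r\le\bar r$, where $\bar r=\bar r(\Gamma)\le\frac12$ is so small that $|\Gamma(p,q)-\Gamma|\le s(\Gamma)/2$ for $|p|,|q|\le4\bar r$. Let $Z$ be the part of $A_+\Pi_rF$ in which both created momenta have modulus in $(r,4r]$. As $\Pi_rF$ has no particle in this range, $Z$ is an orthogonal projection of $A_+\Pi_rF$, and
\begin{equation}\label{eq:Zlow}
\|Z\|^2=\frac2N\sum_{b,b'}\sum_{r<|p|,|q|\le4r}|d(p+q)|^2\Big\|\sum_a\Gamma^a_{bb'}(p,q)\fa_a(p+q)\Pi_rF\Big\|^2\ge c\,s(\Gamma)^2\,rE(r).
\end{equation}
For the inequality, note that given $|p+q|\le r$, every $p\in(2r,3r]$ occurs in the sum. On the states of $Z$ we have $\mathcal K\le r^{1/4}+2(5r)^{1/4}\le4r^{1/4}$. So $Z=\Pi_{256r}Z$ and $\cE(Z)\le Cr^2\|Z\|^2$.

\emph{Step 2: the hole-filling inequality.} Since $A_+^*$ preserves the range of $\Pi_{256r}$,
\[
\|Z\|^2=-\langle AZ,F\rangle+\langle A_+Z,F\rangle-\langle Z,A_+(\Pi_{256r}-\Pi_r)F\rangle.
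\]
Let $r_j=4096^jr$. By \eqref{eq:F}, the first term is at most $C(r+\sqrt\lambda)\sqrt Q\|Z\|$ in modulus. By Lemma \ref{lem:Aplus}, the third is at most $C|\Gamma|r^{1/2}\|Z\|(E(r_1)-E(r))^{1/2}$.

Consider a basis state occurring in $A_+Z$. It has a momentum of modulus larger than $r$, because the states of $Z$ have two. So it lies in the range of $\Pi_{r_j}-\Pi_{r_{j-1}}$ for some $j\ge1$. If $j\ge2$, the weights $\varsigma$ of the two newly created particles add up to more than $(8^{j-1}-4)r^{1/4}$. In all cases the state has a momentum of modulus at least $cr_j$. Let $\Phi_j$ be the projection of $(\Pi_{r_j}-\Pi_{r_{j-1}})F$ on the states with this property. Then $\|\Phi_j\|\le Cr_j^{-1}(E(r_j)-E(r))^{1/2}$, and by Lemma \ref{lem:Aplus},
\[
|\langle A_+Z,F\rangle|\le\sum_{j\ge1}|\langle A_+Z,\Phi_j\rangle|\le C|\Gamma|r^{1/2}\|Z\|\sum_{j\ge1}64^{-j}\big(E(r_j)-E(r)\big)^{1/2}.
\]
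Divide by $\|Z\|$, square, and use \eqref{eq:Zlow}. With $\varkappa=C|\Gamma|^2/s(\Gamma)^2\ge1$, we obtain
\begin{equation}\label{eq:hole}
E(r)\le\frac C{s(\Gamma)^2}\Big(r+\frac\lambda r\Big)Q+\varkappa\sum_{j\ge1}64^{-j}\big(E(r_j)-E(r)\big).
\end{equation}

\emph{Step 3: decay.} Put $\eta_1=16\eta$. If $c_0$ is small enough, then $\eta_1\le\frac14$ and
\[
\varkappa\sum_{j\ge1}64^{-j}(4096^{j\eta_1}-1)\le\tfrac12.
\]
Let $r_*=64\lambda^{1/(2-\eta_1)}\ge64/N$ and $E^*=\sup_{r\ge r_*}r^{-\eta_1}E(r)<\infty$. For $r_*\le r\le\bar r$ we have $r+\lambda/r\le2r^{\eta_1}$, so \eqref{eq:hole} gives
\[
\Big(1+\frac\varkappa{63}\Big)r^{-\eta_1}E(r)\le CQ+\Big(\frac12+\frac\varkappa{63}\Big)E^*.
\]
For $r>\bar r$ we have $r^{-\eta_1}E(r)\le CQ$ directly. Hence $E^*\le CQ$.

\emph{Step 4: conclusion.} Only two-particle states contribute to $\langle A_+X,F\rangle$. For $r\ge r_*$, such a state in the range of $\Pi_{2r}-\Pi_r$ has a momentum of modulus at least $r/32$. By \eqref{eq:F} and Lemma \ref{lem:Aplus},
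\[
2Q\le C|k|\Big(r_*^{1/2}\|F\|+\sum_{r=r_*,2r_*,4r_*,\dots}r^{-1/2}E(2r)^{1/2}\Big)\le C|k|\sqrt Q\Big(\sqrt{r_*/\lambda}+r_*^{(\eta_1-1)/2}\Big).
\]
Thus $Q\le Ck^2\lambda^{-(1-\eta_1)/(2-\eta_1)}\le Ck^2\lambda^{-1/2+\eta_1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Apply Proposition \ref{prop:upper}, \eqref{eq:spec} and \eqref{eq:mart} to the real and imaginary parts of $\hat u_a(k)$. For $1\le t\le N^{3/2}$, we get
\begin{equation}\label{eq:incr}
\sup_{s\le t}\E|\hat u_a(k,s)-\hat u_a(k,0)|^2\le Ck^2t^{3/2-4\eta}.
\end{equation}
This bounds $\mathcal D_a$. Next, $\mathcal W_a(t)^2\le CN^{-1}\sum_{k\ne0}k^{-2}\wedge t^{3/2-4\eta}\le Ct^{3/4-2\eta}$. Finally, for small $k$, choose $t=c|k|^{-2/(3/2-4\eta)}\in[1,N^{3/2}]$ so that the right-hand side of \eqref{eq:incr} is at most $1/16$. All time averages of $\hat u_a(k)$ up to time $t$ then have norm at least $3/4$. Hence $\tau_a(k)\ge t\ge c|k|^{-4/3-\eta}$.
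\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

We return to \eqref{eq:On}, whose tensor is non-degenerate since $\gamma\ne0$. Fix $\eps$ as in Proposition \ref{prop:test}; we will obtain $\eps_n=2\eps$. We may assume $k>0$, and we take $X$ as in \eqref{eq:X}. By translation invariance, $\E[X_tX_0]=\operatorname{Re}\E[\hat u_0(k,t)\overline{\hat u_0(k,0)}]$. So the increments and time averages of $X$ and of $\hat u_0(k)$ have the same second moments.

\subsection{The relaxation time}

We claim that
\begin{equation}\label{eq:QX}
\lambda Q_\lambda(X)\le Ck^{-1}\lambda^{3/4-\eps}\qquad\text{for }k^2\le\lambda\le1.
\end{equation}
Since $\lambda Q_\lambda(X)\le1$, we may assume that $\lambda$ is small and that $k\ge C_1\lambda^{3/4}$. Let $\ell$ be the largest power of $M^2$ below $\lambda^{1/4}/k$. Then $\ell\ge M^{-2}\lambda^{-1/4}$ and $C_1\ell\le\lambda^{-1/2}$, so Proposition \ref{prop:test} provides a function $F$. It is independent of $X$, so $\langle X,F\rangle=0$. By Lemma \ref{lem:res} with $Y=X$,
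\[
kQ_\lambda(X)=\langle g^*,(\lambda-S)F\rangle+\langle g^*,kX-AF\rangle\le Q_\lambda(X)^{1/2}\big(\|F\|_{1,\lambda}+\|AF-kX\|_{-1,\lambda}\big).
\]
Hence $\lambda Q_\lambda(X)\le C\ell^\eps(\lambda k^{-2}\ell^{-1}+\ell\lambda^{1/2})$, which gives \eqref{eq:QX}. With \eqref{eq:spec}, this proves \eqref{eq:T4}. Taking $t=Ck^{-1/(3/4-\eps)}$ gives \eqref{eq:T1}.

\subsection{The width}

Let $t\le N$ be large, $\lambda=t^{-1-2\eps}$, and $c_1t^{-3/4}\le k\le2c_1t^{-3/4}$. The spectral measure $\nu_X$ has mass one. If $c_1$ is small, \eqref{eq:incr} gives
\[
\nu_X(|\omega|>1/t)\le\frac Ct\int_0^t\E(X_s-X_0)^2ds\le Ck^2t^{3/2}\le\frac14.
\]
By \eqref{eq:spec} and \eqref{eq:QX}, $\nu_X(|\omega|\le\lambda)\le2\lambda Q_\lambda(X)\le Ct^{-\eps/2+2\eps^2}\le\frac14$. Half of the mass therefore lies in $\lambda<|\omega|\le1/t$, and
\[
\E(X_t-X_0)^2=2\int(1-\cos\omega t)\,\nu_X(d\omega)\ge c(\lambda t)^2=ct^{-4\eps}.
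\]
There are at least $cNt^{-3/4}$ such modes $k$. So $\mathcal W_0(t)^2\ge ct^{3/4-4\eps}$, which is \eqref{eq:T2}.

\subsection{The diffusivity}

Let $t\le1/k$ be large and $\lambda=t^{-1-\eps}$, so that $k\le\lambda^{3/4}$. Apply Proposition \ref{prop:test} with $\ell$ the largest power of $M^2$ below $\lambda^{-1/2}/C_1$. As $\|kX\|_{-1,\lambda}^2\le k^2/\lambda\le\lambda^{1/2}$, we have
\[
\|F\|_{1,\lambda}^2+\|AF\|_{-1,\lambda}^2\le C\lambda^{1/2-\eps}.
\]
By Lemma \ref{lem:res} with $Y=AX$, $k=-\langle AX,F\rangle=-\langle g,(\lambda-S+A)F\rangle$. Hence $Q_\lambda(AX)\ge ck^2\lambda^{\eps-1/2}$. On the other hand, by \eqref{eq:spec},
\[
Q_\lambda(AX)\le\lambda^{-1}\nu_{AX}(|\omega|\le1/t)+2\lambda t\,Q_{1/t}(AX).
\]
By Proposition \ref{prop:upper}, the last term is at most $Ck^2\lambda t^{3/2}=Ck^2\lambda^{\eps-1/2}t^{-\eps/2+\eps^2}$, which is negligible for large $t$. So $\nu_{AX}(|\omega|\le1/t)\ge ck^2\lambda^{1/2+\eps}$, and \eqref{eq:spec} gives
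\[
\E\Big(\int_0^t(AX)_s\,ds\Big)^2\ge ck^2t^2\lambda^{1/2+\eps}\ge ck^2t^{3/2-2\eps}.
\]
With \eqref{eq:mart}, this proves \eqref{eq:T3} and completes the proof of Theorem \ref{thm:lower}. \qed

\appendix

\section{Proof of Lemma \ref{lem:rho}}\label{app}

Let $h=(\log R)^2$ and $\Phi_\theta(y)=W(y)-W(0)-|y|$. This function is $\Lambda$-Lipschitz and vanishes at $0$. Let $\theta'$ be an independent copy of $\theta$. We first bound the probability that the origin is a near maximum of both potentials along a Brownian curve.

\begin{lemma}\label{lem:pers}
Let $B$ be a two-sided Brownian motion in $\R^n$, independent of $(\theta,\theta')$. For $s_1,s_2\in[0,\ell]$,
\[
\PP\big(\Phi_\theta(B(s))\vee\Phi_{\theta'}(B(s))\le3\Lambda h\ \text{ for all }s\in[-s_1,s_2]\big)\le\frac{CR^\eps}{(1+s_1)(1+s_2)}.
\]
\end{lemma}

\begin{proof}
In Steps 1 to 3, constants are absolute and $n$ is large.

\emph{Step 1: linearization at one scale.} Call a level $j\in\{2,\dots,j_*\}$ \emph{admissible} if $n^{j_*-j}\ge M$ and $6n^jh\le M^{j-1}$. Put
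\[
e_j=-(\sin\theta_{j,i})_{i\le n},\qquad g_j=\sum_{m=j}^{j_*}n^{j-m}e_m,
\]
and define $e_j',g_j'$ from $\theta'$ in the same way. Then $|g_j-e_j|\le2/\sqrt n$.

Let $j$ be admissible and $|y|\le M^j$, and multiply $\Phi_\theta(y)$ by $n^{j-j_*}$. By Taylor's formula, the levels $m\ge j$ of \eqref{eq:W} contribute $g_j\cdot y$, up to an error $|y|^2M^{-j}$. The levels $m<j$ contribute at most $4n^2M^{j-1}$ in absolute value. The terms $n^{j-j_*}|y|$ and $3n^{j-j_*}\Lambda h$ are at most $M^{j-1}$. Therefore
\begin{equation}\label{eq:lin}
\Phi_\theta(y)\le3\Lambda h\quad\Longrightarrow\quad g_j\cdot y\le M^{-j}|y|^2+5n^2M^{j-1},
\end{equation}
and likewise for $\theta'$.

\emph{Step 2: crossing one annulus.} Call $j$ \emph{good} if $|e_j|^2$ and $|e_j'|^2$ are at least $n/4$. By Hoeffding's inequality, this fails with probability at most $2e^{-n/8}\le M^{-4}$. At a good level $|g_j|,|g_j'|\ge\sqrt n/3$, and the cosine $\vartheta_j$ of the angle between $g_j$ and $g_j'$ satisfies
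\[
|\vartheta_j|\le9(|e_j\cdot e_j'|+5)/n.
\]
Fix $\theta,\theta'$, a good admissible level $j$, and $y_0$ with $|y_0|=M^{j-1}$. Let $\tilde B$ be a Brownian motion started at $0$. We bound the probability that $y_0+\tilde B$ reaches the sphere of radius $M^j$ while keeping $\Phi_\theta\vee\Phi_{\theta'}\le3\Lambda h$.

Let $t_j=M^{2j}/(100n)$. Doob's inequality gives $\PP(\sup_{s\le t}|\tilde B(s)|^2>16nt)\le2^{n/2}e^{-4n}$. By a union bound over $C\log M$ dyadic times, outside an event of probability at most $M^{-2}$,
\[
|y_0+\tilde B(s)|^2\le66n(s+M^{2j-2})<M^{2j}\qquad\text{for all }s\le t_j.
\]
In this case, by \eqref{eq:lin}, a successful crossing forces the two real Brownian motions $g_j\cdot\tilde B/|g_j|$ and $g_j'\cdot\tilde B/|g_j'|$ to stay below the line $\mathsf a+\mathsf bs$ on $[0,t_j]$, where
\[
\mathsf a=7n^2M^{j-1},\qquad\mathsf b=66nM^{-j}.
\]
Let $\mathcal N$ be the standard normal distribution function. For each of the two motions, this event has probability
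\[
\mathcal N\Big(\frac{\mathsf bt_j+\mathsf a}{\sqrt{t_j}}\Big)-e^{-2\mathsf{ab}}\mathcal N\Big(\frac{\mathsf bt_j-\mathsf a}{\sqrt{t_j}}\Big)\le\frac{\mathsf a}{\sqrt{t_j}}+2\mathsf{ab}\le\frac{Cn^3}M.
\]
The two motions have correlation $\vartheta_j$. For Brownian motions $\beta,\beta'$ with correlation $\vartheta$, Nelson's hypercontractivity \cite[Chapter 5]{Ja} gives $\E[f_1(\beta)f_2(\beta')]\le\|f_1\|_{L^{1+|\vartheta|}}\|f_2\|_{L^{1+|\vartheta|}}$. The crossing probability is thus at most
\[
(Cn^3/M)^{2/(1+|\vartheta_j|)}+M^{-2}\le p_j:=Cn^6M^{-2+18|e_j\cdot e_j'|/n}.
\]
If $j$ is not good, set $p_j=1$.

\emph{Step 3: averaging over the potentials.} The bound $p_j$ depends only on the angles of level $j$, so the $p_j$ are independent. The variable $e_j\cdot e_j'$ is a sum of $n$ independent centered terms in $[-1,1]$, so $\E e^{s|e_j\cdot e_j'|}\le2e^{ns^2/2}$. Take $s=36\log M/n$ and recall that $(\log M)^2=n\log n$. We get
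\begin{equation}\label{eq:pj}
\E p_j^2\le n^CM^{-4},\qquad\E p_j\le n^CM^{-2}.
\end{equation}

\emph{Step 4: all scales.} For $i=1,2$, let $j_i$ be the largest $j\ge1$ with $hM^{2j}\le s_i$, or $0$ if there is none. Then $M^{2j_i}\ge c(1+s_i)/h$. If $j_i\ge1$, the corresponding half of $B$ reaches radius $M^{j_i}$ by time $s_i$, except with probability $Ce^{-ch}\le CR^{-10}$. Given $\theta,\theta'$, the two halves are independent. By the strong Markov property, the probability in the lemma is at most
\[
\E\prod_{i=1,2}\ \prod_{j\le j_i\text{ admissible}}p_j+CR^{-10}.
\]
The first condition of admissibility excludes at most $C$ levels. As $n\le\sqrt M$, the second excludes only levels with $M^j\le(6Mh)^2$. By \eqref{eq:pj}, the expectation is at most $Ch^8R^\eps M^{-2j_1-2j_2}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rho}]
By stationarity, take $x=0$. For every center $o$,
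\[
\frac{f(0)^R}{Z_I^R}\le q_\theta:=\Big(\int_Ie^{\Phi_\theta(H(s))}ds\Big)^{-1}.
\]
The right-hand side does not depend on $o$, so \eqref{eq:fint} gives $\rho_I(0)\le C\,\E_\theta\,q_\theta^{1-1/R}$. Keeping in the integral only a short interval with endpoint $0$, we see that
\begin{equation}\label{eq:q}
q_\theta\le C\Lambda\Big(1+\sup_{|s|\le1}|V(s)|\Big).
\end{equation}
In particular $\|\rho_I(0)\|_{L^4}\le C\Lambda$.

Realize $V$ as $\varphi*dB$. Since $N\ge8\ell$, $B$ is a two-sided Brownian motion on $[-\ell-1,\ell+1]$. By \eqref{eq:HB} and a union bound over unit intervals, the event
\[
\mathcal G=\Big\{\sup_{|s|\le\ell+1}\big(|H(s)-B(s)|+|V(s)|\big)\le h\Big\}
\]
has probability at least $1-CR^{-100}$. Suppose that $\mathcal G$ holds and that $\Phi_\theta(B(s))>3\Lambda h$ for some $s\in I\cap[-\ell,\ell]$. Then $\Phi_\theta(H)\ge h$ on a subinterval of $I$ of length $\frac12$, so $q_\theta\le2e^{-h}$. Now write the square of the $\theta$-average using two copies $\theta,\theta'$. By \eqref{eq:q} and Lemma \ref{lem:pers},
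\[
\E\rho_I(0)^2\le C(\Lambda h)^2R^\eps w_I(0)^2+CR^{-20}.
\]
As $w_I\ge1/(2\ell)$, this is the first bound.

For the second, distinguish whether $|\zeta|\le h\|\zeta\|$ or not. The first case follows from the bound just proved. Since $\zeta$ is Gaussian, the other case contributes at most
\[
\|\rho_I(0)\|_{L^4}\,\big\|\zeta\mathbf 1_{|\zeta|>h\|\zeta\|}\big\|_{L^4}\le CR^{-10}\|\zeta\|.\qedhere
\]
\end{proof}

\end{document}
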